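\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Icosahedral base change and descent]{Base change and descent for $\GL_n$ along icosahedral extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70}

\begin{abstract}
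Let $E_0$ be an $A_5$-extension, without real places, of a totally real field $F_0$, and let $F\supset F_0$ be any number field linearly disjoint from $E_0$. We prove weak base change, automorphic induction and descent along $E_0F/F$ for all cuspidal representations of $\GL_n$, for every $n$. For an arbitrary $A_5$-extension we deduce the same statements from the holomorphy of the Hecke twists of two-dimensional Artin $L$-functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M/F$ be an extension of number fields. Through the local Langlands correspondence, an isobaric automorphic representation $\pi$ of $\GL_n(\A_F)$ has a parameter at each place. An isobaric representation $\Pi$ over $M$ is a \textbf{weak base change} of $\pi$ if its parameters are the restrictions of those of $\pi$ at almost all places. One then says that $\Pi$ \textbf{descends} to $\pi$. Inducing parameters from $M$ to $F$ defines \textbf{weak automorphic induction} in the same way.

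For cyclic extensions the theory is due to Langlands \cite{La} and Arthur--Clozel \cite{AC}. Getz \cite{Ge} formulated conjectural trace identities which would treat nonsolvable extensions, with the icosahedral case as the main example; see also \cite{GH}. The unconditional nonsolvable results in the literature concern special representations. Dieulefait \cite{Di} lifts classical newforms to totally real fields, Dieulefait and Guill\'an-Rial \cite{DG} treat Hilbert newforms over five real quadratic fields, and Kim \cite{Ki} induces particular characters of quintic fields. In this paper we treat all cuspidal representations in all ranks, along a class of nonsolvable extensions which exist over every number field.

\subsection{Icosahedral extensions}
Let $E/F$ be Galois with group $\Gamma\cong A_5$. By Tate's lifting theorem there is a representation $\rho:\Gal(\overline F/F)\to\GL_2(\CC)$ whose projectivization cuts out $E$. Its restriction to $E$ is $\xi\oplus\xi$ for a Hecke character $\xi$. We say that $E/F$ has \textbf{odd origin} if $E=E_0F$, where $E_0$ is an $A_5$-extension without real places of a totally real subfield $F_0\subset F$.

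\begin{thm}\label{main}
Suppose that $E/F$ has odd origin. Let $n\geq1$ and let $M=E^C$, where $C\leq\Gamma$ is cyclic, possibly trivial.
\begin{enumerate}
\item Every cuspidal representation of $\GL_n(\A_F)$ has a weak base change to $M$.
\item Every cuspidal representation of $\GL_n(\A_M)$ has a weak automorphic induction to $F$.
\item If $\Pi$ is a $\Gamma$-invariant cuspidal representation of $\GL_n(\A_E)$, then exactly one of $\Pi$ and $\Pi\otimes\xi$ descends to $F$, and the descent is unique.
\end{enumerate}
\end{thm}

For the extensions considered in \cite{Ge} this reads as follows.

\begin{cor}\label{main-cor}
Let $\widetilde E/F$ have group $\mathrm{SL}_2(\mathbb F_5)$, and suppose that its $A_5$-subextension has odd origin. Then every cuspidal representation of $\GL_n(\A_F)$ has a weak base change to $\widetilde E$, and every Galois-invariant cuspidal representation of $\GL_n(\A_{\widetilde E})$ descends uniquely to $F$.
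\end{cor}

\begin{rem}
Every number field has infinitely many extensions of odd origin; take $F_0=\mathbb Q$. The representations need not be algebraic or self-dual, and they satisfy no local condition. We assert compatibility only at almost all places, and we do not treat the fixed fields of noncyclic proper subgroups.
\end{rem}

\subsection{The role of the Artin conjecture}
For a finite extension $K/F$ consider the following statement.
\begin{itemize}
\item[$(A_K)$] For every unitary Hecke character $\chi$ of $K$, the function $L(s,\rho_K\otimes\chi)$ is holomorphic for $0<\mathrm{Re}(s)<1$.
\end{itemize}
Theorem \ref{main} is the combination of the next two theorems.

\begin{thm}\label{general}
Let $E/F$ be any $A_5$-extension of number fields. If $(A_K)$ holds for all finite $K/F$, then the conclusions of Theorem \ref{main} hold.
\end{thm}

\begin{thm}\label{artin}
If $E/F$ has odd origin, then $\rho_K$ is automorphic for every finite $K/F$. In particular $(A_K)$ holds.
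\end{thm}

\begin{rem}
In \cite{Ge} base change and descent serve as a route towards the Artin conjecture. Theorem \ref{general} goes in the opposite direction. Proofs of Artin holomorphy for representations with finite image have very recently been given; see \cite{Li} and the work of Alp\"oge, Chen and OpenAI discussed there. They cover the characters $\chi$ of finite order in $(A_K)$. We need all Hecke characters, and we do not use these results.
\end{rem}

\subsection{The trace identity}
Suppose that $\rho_v=\mu_{1,v}\oplus\mu_{2,v}$ at every place. The characters $\mu_i=\prod_v\mu_{i,v}$ of $\A_F^\times$ are not automorphic. We nevertheless insert them in the geometric side of the infinitesimal Jacquet--Rallis trace formula \cite{JR}. Replacing the parameter of an Eisenstein series by the Satake parameters of a cusp form is an idea familiar from Ikeda's lifting \cite{Ik}.

The partial Fourier transform of the resulting distribution is governed by the functions $L(s,\rho_K\otimes\chi)$ for $K$ of degree $n$. By induction on $n$, the distribution is a superposition of Kuznetsov formulae for $\GL_n$ over $F$. Its polar part comes from the fields $K$ over which $\rho$ becomes reducible, and is a Jacquet--Zagier trace formula \cite{JZ} over $M$. Comparing the two gives automorphic induction. The comparison is endoscopic at each place, as in \cite{Ka,Wa}, but not globally.

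The same distribution proves Theorem \ref{artin}, because a Fourier transform in the matrix variable mixes fields of different signatures. The induction used there is modeled on W.~Zhang's local argument in \cite[\S4]{Zh}.

Section \ref{sec-not} fixes notation and \S\ref{sec-test} introduces the distribution and our test functions. Section \ref{sec-sign} passes from totally real fields to all fields. The trace identity is proved in \S\ref{sec-trace}. Section \ref{sec-proofs} removes the auxiliary local conditions, and \S\ref{sec-desc} deduces descent.

\section{General notation}\label{sec-not}

\subsection{Groups and measures}
We write $\A=\A_F$ and $G=G_n=\GL_n$. The diagonal torus is $T$, and $N,\overline N$ are the upper and lower unipotent subgroups. Fix a nontrivial character $\psi$ of $\A/F$ and use self-dual additive measures. The symbol $\one$ denotes the characteristic function of the integral points, and $\res$ denotes a resultant. We sometimes integrate a non-invariant function over an affine quotient $G/G'$. In that case representatives are chosen measurably, place by place, of polynomially bounded size, and integral when possible.

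\subsection{Systems of parameters}\label{ssec-sys}
Cuspidal representations are assumed unitary. A \textbf{system} over a number field $k$ is a family $\Sigma=(\Sigma_v)$ of local parameters of fixed dimension. We identify isobaric representations with their systems, and write $\Sigma_{k'}$ and $\Ind\Sigma$ for restriction and induction. A system is \textbf{automorphic outside $S$} if it agrees outside $S$ with an isobaric sum of cuspidal representations. It is \textbf{automorphic} if this holds for some finite $S$.

Let $\Sigma$ be restricted or induced from a cuspidal representation, and suppose it agrees almost everywhere with some automorphic representation. Then it is automorphic in our sense. Indeed, it agrees with some $\boxplus\,\Pi_i|\det|^{a_i}$, with $a_i$ real. By Cauchy--Schwarz and \cite{JS} the Dirichlet series $\log L^S(s,\Sigma\otimes\overline\Sigma)$ converges for $s>1$. Hence all $a_i\leq0$, and they vanish because the central character is unitary.

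Let $\langle\Sigma,\Sigma'\rangle$ be the order of the pole of $L^S(s,\Sigma\otimes\Sigma'^\vee)$ at $s=1$. Cuspidal representations are orthonormal for this pairing \cite{JS,Sh}.

\subsection{Subgroups of $A_5$}
The representation $\rho_K$ is reducible exactly when $\Gal(EK/K)$ is cyclic. Let $C\leq\Gamma$ have prime order $\ell\in\{2,3,5\}$, and put $M=E^C$. Then $C$ has index two in its normalizer, and distinct conjugates of $C$ meet trivially. Let $\iota$ be the nontrivial automorphism of $M/F$. We have
\[
\rho_M=\xi_1\oplus\xi_2,\qquad \xi_1^\iota=\xi_2,
\]
and $\eta:=\xi_2/\xi_1$ generates the character group of $C$. For isobaric $\sigma,\sigma'$ over $M$, Mackey's formula and cyclic base change give
\begin{equation}\label{mackey}
\langle\Ind\sigma,\Ind\sigma'\rangle=\langle\sigma,\sigma'\rangle+\langle\sigma^\iota,\sigma'\rangle+\sum_g\langle\sigma_E,(\sigma'_E)^g\rangle .
\end{equation}
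Here $g$ runs over the double cosets of $C$ outside its normalizer.

\section{Test functions}\label{sec-test}

In \S\S\ref{sec-test}--\ref{sec-trace} we assume that $\rho_v=\mu_{1,v}\oplus\mu_{2,v}$ for every $v$, in an arbitrary order. This holds if $\rho$ is unramified at all finite places. Put $\mu_i=\prod_v\mu_{i,v}$, $\kappa=\mu_1/\mu_2$ and $\omega=\mu_1\mu_2$. The character $\omega=\det\rho$ is trivial on $F^\times$.

\subsection{The distribution}
Let $\X_n$ be the space of triples $x=(X,y,z)$, where $X$ is an $n\times n$ matrix, $y$ is a column and $z$ is a row. The group $G$ acts by $gx=(gXg^{-1},gy,zg^{-1})$. Put
\[
\Delta_+(x)=\det(y,Xy,\dots,X^{n-1}y),\qquad \Delta_-(x)=\det(z;zX;\dots;zX^{n-1}).
\]
Call $x$ \textbf{regular} if both are nonzero; $G$ acts freely on the regular points. Let $\Omega(x)=\mu_1(\Delta_+(x))\mu_2(\Delta_-(x))$. For a Schwartz function $\Phi$ on $\X_n(\A)$ define
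\[
\Lambda_n(\Phi)=\sum_{x\in G(F)\backslash\X_n^{\mathrm{reg}}(F)}\int_{G(\A)}\Phi(gx)\Omega(gx)\,dg .
\]
For $n=0$ this is the identity map of $\CC$.

The expression converges absolutely. To see this, let $a=\mathrm{diag}(a_i)$ be real and positive, and let $x$ be regular with bounded denominator. The two matrices defining $\Delta_\pm(x)$ have no zero row or column, so $\|ax\|^n\gg\max_i a_i^{\pm1}$. By reduction theory $\sum_{x\text{ reg}}|\Phi(gx)|$ is rapidly decreasing on $G(\A)/G(F)$.

Let $\FF_X$ and $\FF_V$ be the partial Fourier transforms with kernels $\psi(\tr XX')$ and $\psi(zy'+z'y)$. They commute with each other and with $G$. Let $\X_n^\circ$ be the set of regular $x$ such that $zy\neq0$, $zXy\neq0$, and the characteristic polynomial $P_X$ is separable.

\subsection{Voronoi summation}
Let $P\in F[t]$ be monic and separable of degree $n$. Put $K=F[t]/P$, let $\theta$ be the class of $t$, and let $T_K\subset G$ be the torus $K^\times$. Identify columns with $K$ by the power basis, and rows with $K$ by the trace form. The regular orbits with $P_X=P$ are those of $(\theta,1,\alpha)$ for $\alpha\in K^\times$. They contribute $\Theta(\phi_P,1)$ to $\Lambda_n(\Phi)$, where
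\begin{align*}
\phi_P(y,z)&=\mu_2(\operatorname{disc}P)\int_{G(\A)/T_K(\A)}\Phi(g(\theta,y,z))\kappa(\det g)\,dg,\\
\Theta(\phi,a)&=\sum_{\alpha\in K^\times}\int_{\A_K^\times}\phi(t,\alpha a/t)\,\mu_1(\N t)\mu_2(\N(\alpha a/t))\,d^\times t .
\end{align*}
The function $\phi_P$ is Schwartz. Replacing $\Phi$ by $\FF_V\Phi$ replaces it by its Fourier transform $\widehat\phi_P$.

Suppose that $K$ is a field. The Mellin transform of $\Theta(\phi,\cdot)$ is
\[
Z(\phi,\chi)=\iint\phi(y,z)\mu_1(\N y)\mu_2(\N z)\chi(yz)\,d^\times y\,d^\times z .
\]
This is an Euler product of pairs of Tate integrals, hence a holomorphic multiple of the complete $L$-function of $\rho_K\otimes\chi$. The local and global functional equations \cite{Ta} give
\[
Z(\phi,\chi)=Z(\widehat\phi,\chi^{-1}\omega_K^{-1}|\cdot|).
\]
Under $(A_K)$ the only possible poles are at $\chi=\nu^{-1}$ and $\chi=\nu^{-1}|\cdot|$, where $\nu$ is a character contained in $\rho_K$. By Brauer's theorem the $L$-function is a quotient of entire functions of finite order, so we may shift contours:
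\begin{equation}\label{voronoi}
\Theta(\phi,a)-\frac{\omega_K(a)}{|a|}\Theta(\widehat\phi,a^{-1})=\frac1{\mathrm{vol}(\A_K^1/K^\times)}\sum\Res Z(\phi,\chi)\chi(a)^{-1}.
\end{equation}

Let $u$ be a finite place of $F$. If $\phi_u$ is supported in $(K_u^\times)^2$, there is no pole at $\nu^{-1}$. Indeed the local integral is then entire, while the local $L$-factor has a pole of at least the order of the global one. Likewise there is no pole at $\nu^{-1}|\cdot|$ if $\widehat\phi_u$ is supported in $(K_u^\times)^2$. Applying \eqref{voronoi} to each field factor of each algebra $K$ gives the following.

\begin{lem}\label{lem-V}
Assume $(A_K)$ for $[K:F]\leq n$. Let $\Phi=\Phi_u\otimes\Phi^u$, where $\Phi_u$ and $\FF_V\Phi_u$ are supported in $\X_n^\circ(F_u)$. Then $\Lambda_n(\Phi)=\Lambda_n(\FF_V\Phi)$. \qed
\end{lem}

\subsection{Lowering the rank}
For $x'=(Y,y,z)\in\X_{n-1}$ put
\[
s^1_{c,d}(x')=\left(\begin{pmatrix}Y&y\\z&d\end{pmatrix},e_n,c\,e_n^t\right),\qquad s^2_{c,d}(x')=s^1_{c,d}(Y+dyz,dy,dz),
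\]
where $e_n$ is the last basis vector. For $j=1,2$ put
\[
\Phi^j_{c,d}(x')=\int_{G_n/G_{n-1}}\Phi(g\,s^j_{c,d}(x'))\kappa(\det g)\,dg .
\]
The quadric $zy=c\neq0$ is $G_n/G_{n-1}$. Moreover
\[
\Delta_+(s^1_{c,d}x')=(-1)^{n-1}\Delta_+(x'),\qquad \Delta_-(s^1_{c,d}x')=(-1)^{n-1}c^n\Delta_-(x').
\]
So if $\Phi$ is supported in $zy\neq0$ at some place, then
\begin{equation}\label{lower}
\Lambda_n(\Phi)=\sum_{c\in F^\times}\mu_2(c)^n\sum_{d\in F}\Lambda_{n-1}(\Phi^1_{c,d}).
\end{equation}
The substitution defining $s^2_{c,d}$ is equivariant and multiplies both $\Delta_\pm$ by $d^{n-1}$. Since $\omega$ is automorphic,
\begin{equation}\label{shear}
\Lambda_{n-1}(\Phi^1_{c,d})=\Lambda_{n-1}(\Phi^2_{c,d})\qquad(d\in F^\times).
\end{equation}

\subsection{Clean functions}
We shall avoid all singular orbits by a condition at one finite place $u$. Every function on $\X_0$ is \textbf{$j$-clean}. For $n\geq1$, a Schwartz function $\Phi$ on $\X_n(F_u)$ is \textbf{$j$-clean} if it is supported in $\X_n^\circ$ and each slice
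\[
x'\longmapsto\Phi(g\,s^j_{c,d}(x')),\qquad g\in G_n(F_u),\ c,d\in F_u^\times,
\]
is supported in $\X^\circ_{n-1}$ and has $j$-clean transform under $\FF_V$. The $j$-clean functions form a vector space. It is stable under $G_n(F_u)$, under scaling $y$ or $z$, and under multiplication by locally constant functions of $zy$.

Put $\X^j_0=\X_0$. Let $\X^j_n$ consist of the points $g\,s^j_{c,d}(x')\in\X_n^\circ$ with $x'\in\X^j_{n-1}$. It is a dense open $G$-stable subvariety of $\X_n$. Put $q_1(X)=\frac12\tr X^2$ and $q_2(X)=\tr X$.

\begin{lem}\label{lem-clean}
If $a\in C_c^\infty(\X^j_n(F_u))$, then $\psi(\lambda q_j(X))a$ is $j$-clean for all sufficiently large $|\lambda|$.
\end{lem}

\begin{proof}
The nonzero slices $a'$ of $a$ have $(c,d)$ in a compact subset of $(F_u^\times)^2$. They lie in finitely many $G_{n-1}(F_u)$-orbits in $C_c^\infty(\X^j_{n-1}(F_u))$. On a slice the phase is $\lambda q_j(Y)+\beta zy$ plus a constant, where $\beta=\lambda$ if $j=1$ and $\beta=\lambda d$ if $j=2$. For large $|\beta|$, completing the square gives exactly
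\[
\FF_V\big(\psi(\beta zy)a'\big)(Y,y,z)=|\beta|^{1-n}\psi(-zy/\beta)\,a'(Y,-y/\beta,-z/\beta).
\]
The lemma follows by induction and the stability properties above.
\end{proof}

\section{From totally real fields to all fields}\label{sec-sign}

\begin{prop}\label{prop-X}
Assume $(A_K)$ for $[K:F]<n$. If $\Phi=\Phi_u\otimes\Phi^u$ and $\Phi_u$ is $1$-clean, then $\Lambda_n(\Phi)=\Lambda_n(\FF_X\Phi)$.
\end{prop}

\begin{proof}
Formula \eqref{lower} applies to both $\Phi$ and $\FF_X\Phi$. By Lemma \ref{lem-V} and induction on $n$,
\[
\Lambda_{n-1}(\Phi^1_{c,d})=\Lambda_{n-1}(\FF_V\Phi^1_{c,d})=\Lambda_{n-1}(\FF_X\FF_V\Phi^1_{c,d}).
\]
Now apply Poisson summation in $d$. The composite of $\FF_X\FF_V$ with the Fourier transform in $d$ is the Fourier transform on $n\times n$ matrices. It takes $\Phi^1_{c,\bullet}$ to $(\FF_X\Phi)^1_{c,\bullet}$.
\end{proof}

Let $K_v$ be an \'etale $F_v$-algebra of degree $n$, with a fixed basis, and let $\theta$ generate it. Let $\chi$ be a quasi-character of $K_v^\times$ with $|\chi|=|\cdot|^\beta$ and $0<\beta<1$. Define
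\[
D_{\theta,\chi}(\Phi)=\int_{G/T_K}\kappa(\det g)\iint\Phi(g(\theta,y,z))\mu_1(\N y)\mu_2(\N z)\chi(yz)\,d^\times y\,d^\times z\,dg .
\]
This converges absolutely and is continuous in $\theta$. Up to a nonzero constant it is the local factor of $Z(\phi_P,\chi)$. Call a real matrix \textbf{split} if its eigenvalues are real and distinct.

\begin{lem}\label{lem-real}
Let $F_v=\RR$. For any $K_v$ and $\chi$ as above, there are $\theta$ and $\Phi$ such that $\FF_X\Phi$ is supported on split matrices and $D_{\theta,\chi}(\Phi)\neq0$.
\end{lem}

\begin{proof}
For $\Phi=f(X)\phi(y,z)$ we have
\[
D_{\theta,\chi}(\Phi)=\int_{G/T_K}f(g\theta g^{-1})Z_\phi(g)\,dg,
\]
where $Z_\phi$ is continuous, of polynomial growth, and independent of $f$ and $\theta$. We shall take $\widehat f$ of compact support. The case $K_v=\RR$ is trivial.

Let $K_v=\CC$ and $\theta=i$. The orbit of $\theta$ consists of the matrices $X=B+tJ$ with $t^2=1+|B|^2$, where $B$ is symmetric of trace zero and $J$ is the standard skew matrix. Its invariant measure is $dB/|t|$. As a function on the orbit,
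\[
Z_\phi(X)=\iint\phi(y,z)\,w(X,y,z)\big((zy)^2+(zXy)^2\big)^{\beta-1}dy\,dz,
\]
where $|w|$ is a nonzero constant. Choose $\phi$ compactly supported in $zy\neq0$ with $Z_\phi\not\equiv0$. Since $\beta<1$, dominated convergence shows that $Z_\phi(X)\to0$ as $X\to\infty$.

Suppose that the lemma fails. Take $f=p(B)q(\epsilon t)q(\tr X)$, where $\widehat p\in C_c^\infty(\RR^2\setminus0)$, $\widehat q\in C_c^\infty(\RR)$ and $q(0)=1$. For small $\epsilon$ the Fourier transforms of $f$ and $tf$ are supported on split matrices. Letting $\epsilon\to0$, we find that the two functions of $B$
\[
\frac{Z_\phi(B+tJ)+Z_\phi(B-tJ)}{t},\qquad Z_\phi(B+tJ)-Z_\phi(B-tJ)\qquad(t>0)
\]
have Fourier transforms supported at the origin. They are therefore polynomials, and they tend to zero at infinity. Hence $Z_\phi=0$, a contradiction.

In general write $K_v=\prod K_j$ with $K_j=\RR$ or $\CC$. Let $G'=\prod\GL_\RR(K_j)$, and let $\mathfrak q$ be the orthogonal complement of $\mathfrak g'$ in $\mathfrak{gl}_n$. Choose $\theta_j,f_j,\phi_j$ for each factor. After translating the $\widehat f_j$ by scalar matrices, we may assume that $\bigotimes\widehat f_j$ is supported on split matrices. Put $\phi=\bigotimes\phi_j$ and $f=f_{\mathfrak q}\otimes\bigotimes f_j$. Here $\int f_{\mathfrak q}\neq0$, and $\widehat f_{\mathfrak q}$ has such small support that $\widehat f$ is supported on split matrices.

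Let $\zeta\in\mathfrak g'$ act by distinct scalars on the $K_j$. We evaluate $D_{\theta+\lambda\zeta,\chi}$ on $f(X-\lambda\zeta)\phi$ as $\lambda\to+\infty$. For a small fixed $\epsilon>0$, every $X$ with $|X-\lambda\zeta|\leq\epsilon\lambda$ can be written uniquely as
\[
X=e^{Q/\lambda}(\lambda\zeta+Y)e^{-Q/\lambda},\qquad Q\in\mathfrak q,\ Y\in\mathfrak g',\quad |Q|+|Y|\asymp|X-\lambda\zeta| .
\]
It is conjugate to $\theta+\lambda\zeta$ exactly when $Y$ is $G'$-conjugate to $\theta$. In these coordinates $X-\lambda\zeta$ tends to $Y+[Q,\zeta]$, and $\lambda^{\dim\mathfrak q}dg$ tends boundedly to a positive multiple of $dQ\,dg'$.

The region $|X-\lambda\zeta|>\epsilon\lambda$ contributes $O(\lambda^{-A})$ for every $A$. Indeed, there $f(X-\lambda\zeta)$ decays rapidly in $\lambda+|X|$, while $g$ has a representative of size polynomial in $\lambda+|X|$. By dominated convergence, $\lambda^{\dim\mathfrak q}$ times our value tends to a nonzero multiple of $\int f_{\mathfrak q}\cdot\prod_jD_{\theta_j,\chi_j}(f_j\otimes\phi_j)$.
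\end{proof}

\begin{prop}\label{prop-odd}
If $F$ is totally real and $E$ has no real place, then $(A_K)$ holds for all $K$.
\end{prop}

\begin{proof}
If $K$ is totally real, then $\Gal(EK/K)$ contains all complex conjugations and so equals $\Gamma$. Thus $\rho_K$ is irreducible and totally odd. It is cuspidal automorphic by Pilloni--Stroh \cite{PS}, so the right side of \eqref{voronoi} vanishes.

For general $K$ we use induction on $n=[K:F]$. Let $\chi$ be a Hecke quasi-character of $K$ with $|\chi|=|\cdot|^\beta$ and $0<\beta<1$. Fix two finite places $u,u'$, and let $S_0$ consist of these and the infinite places. For $v\in S_0$ we choose $\theta_v$ and $\Phi_v$ with $D_{\theta_v,\chi_v}(\Phi_v)\neq0$, as follows.
\begin{itemize}
\item At the infinite places use Lemma \ref{lem-real}.
\item At $u$ choose a point $(\theta_u,y,z)\in\X_n^1(F_u)$ with $\theta_u\in K_u$. Apply Lemma \ref{lem-clean} to the characteristic function of a small neighborhood of it. The integrand of $D_{\theta_u,\chi_u}$ is constant on its support, and $\Phi_u$ is $1$-clean.
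\item At $u'$ choose $\FF_V\Phi_{u'}$ in the same way for $\chi^{-1}\omega_K^{-1}|\cdot|$. This suffices because the local $\gamma$-factors are finite and nonzero for $0<\beta<1$.
\end{itemize}
By weak approximation we may assume that all $\theta_v$ equal one $\theta\in K$, with minimal polynomial $P$. At the other places choose $\Phi_v$ with $D_{\theta,\chi_v}(\Phi_v)\neq0$, equal to $\one$ for almost all $v$.

Let $\Phi'$ be any function with the same components as $\Phi$ on $S_0$. Then
\[
\Lambda_n(\Phi')=\Lambda_n(\FF_X\Phi')=\Lambda_n(\FF_V\FF_X\Phi')=\Lambda_n(\FF_V\Phi').
\]
The outer equalities are Proposition \ref{prop-X}, applied at $u$ and at $u'$. The middle one holds because only totally real \'etale algebras contribute.

At a place outside $S_0$, restrict $P_X$ to smaller and smaller neighborhoods of $P$. By dominated convergence $\Theta(\phi'_P,1)=\Theta(\widehat\phi{}'_P,1)$. If $a_v=r(\theta)\in K_v^\times$ for a polynomial $r$, we may take $\Phi'_v(X,y,z)=\Phi_v(X,y,z\,r(X))$ for $P_X$ near $P$. It follows that the left side of \eqref{voronoi}, for $\phi=\phi_P$, vanishes at all id\`eles $a$ trivial on $S_0$. By $K^\times$-invariance and weak approximation it vanishes identically.

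Hence $\Theta(\phi_P,a)$ decays rapidly both as $|a|\to0$ and as $|a|\to\infty$, and $Z(\phi_P,\cdot)$ is entire. Its local factors do not vanish at $\chi$, so the $L$-function has no pole there.
\end{proof}

\section{The trace identity}\label{sec-trace}

In this section $F$ is totally complex, $\rho$ is unramified at all finite places, and $(A_K)$ holds for all $K$.

\subsection{The Kuznetsov expansion}
Call a function $f$ on $G(\A)$ \textbf{null} if $\sum_{\gamma\in G(F)}f(g_1\gamma g_2)=0$ for all $g_1,g_2\in G(\A)$.

\begin{prop}\label{prop-null}
Let $\Phi_u$ be $2$-clean. There is a compact open subgroup $U\leq G(F_u)$ with the following property. If $\one_U\otimes\Phi^u(\cdot,y,z)$ is null for all $y,z$, then $\Lambda_n(\Phi_u\otimes\Phi^u)=0$.
\end{prop}

\begin{proof}
For $c=(c_1,\dots,c_n)$ put $\psi_c(\nu)=\psi(\sum_{k<n}c_k\nu_{k,k+1})$ on $N$, and put $\psi(\bar\nu)=\psi(\sum\bar\nu_{k+1,k})$ on $\overline N$. For $t\in T$ define, locally or globally,
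\[
\mathcal T\Phi(c,t)=\int_G\kappa(\det g)\Big[\iint_{N\times\overline N}\Phi\big(g(\nu t\bar\nu,e_n,c_ne_n^t)\big)\psi_c(\nu)\psi(\bar\nu)\,d\nu\,d\bar\nu\Big]dg .
\]
We check below that the bracket is absolutely integrable over $g$ and summable over rational $c$ and $t$. The matrix in $s^2_{c,d}(Y,y,z)$ is
\[
\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}Y&0\\0&d\end{pmatrix}\begin{pmatrix}1&0\\z&1\end{pmatrix}.
\]
Therefore $\mathcal T\Phi(c,t)=\mathcal T(\FF_V\Phi^2_{c_n,t_n})(c',t')$, where a prime removes the last entry. Apply \eqref{lower}, \eqref{shear} and Lemma \ref{lem-V} repeatedly, as cleanness permits. This gives
\begin{equation}\label{kuz}
\Lambda_n(\Phi)=\sum_{c\in(F^\times)^n}\prod_k\mu_2(c_k)^k\sum_{t\in T(F)}\mathcal T\Phi(c,t).
\end{equation}
The important point is that the non-automorphic weight does not involve $t$.

By the same recursion, $\mathcal T\Phi_u$ is locally constant with compact support in $(F_u^\times)^n\times T(F_u)$. So there are functions $f_c\in C_c^\infty(NT\overline N(F_u))$, finitely many in all, with
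\[
\iint f_c(\nu t\bar\nu)\psi_c(\nu)\psi(\bar\nu)\,d\nu\,d\bar\nu=\mathcal T\Phi_u(c,t).
\]
Choose $U$ so that they are all bi-$U$-invariant. The sum over $t$ in \eqref{kuz} is then the integral, over $g\in G(\A^u)$ and against $\kappa(\det g)$, of
\[
\iint_{[N]\times[\overline N]}\sum_{\gamma\in G(F)}f_{c,g}(\nu\gamma\bar\nu)\psi_c(\nu)\psi(\bar\nu)\,d\nu\,d\bar\nu,\qquad f_{c,g}=f_c\otimes\Phi^u(g(\cdot,e_n,c_ne_n^t)).
\]
Here brackets denote adelic quotients, and only the open cell contributes because of the support of $f_c$. The function $f_{c,g}$ is a combination of translates of a null function. Hence this expression vanishes.

It remains to check convergence. Put
\[
\mathcal W(g_1,g_2)=\sum_{t\in T(F)}\Big|\iint\Phi(g_1\nu t\bar\nu g_2^{-1},g_2e_n,e_n^tg_1^{-1})\psi_{(1,\dots,1)}(\nu)\psi(\bar\nu)\,d\nu\,d\bar\nu\Big| .
\]
After substituting $c_k=\delta_k/\delta_{k+1}$ and $c_n=\delta_n$, we must bound
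\begin{equation}\label{to-bound}
\sum_{\delta\in T(F)}\int_{G(\A)}\mathcal W(g\delta^{-1},g)\,dg .
\end{equation}
Let $a,b$ be the torus components of $g_1,g_2$ in the Iwasawa decompositions relative to $N,\overline N$. The function $\mathcal W$ is polynomially bounded in the $|a_i|^{\pm1}$ and $|b_i|^{\pm1}$, with an exponent independent of $\Phi$. Integration by parts, and smoothness at the finite places, then give the usual gauge estimate
\[
\mathcal W(g_1,g_2)\leq|\det g_1g_2^{-1}|^A\,\Xi(a^{-1})\Xi(b),\qquad \Xi(b)=\varphi(b_1/b_2,\dots,b_{n-1}/b_n,b_n),
\]
where $\varphi\geq0$ is a Schwartz function on $\A^n$.

Thus \eqref{to-bound} is at most $\int_{G(\A)/G(F)}\mathcal E_1\mathcal E_2$. Here $\mathcal E_1$ is the sum of $\Xi(a^{-1})$ over $G(F)/N(F)$, and $\mathcal E_2$ is the sum of $\Xi(b)$ over $G(F)/\overline N(F)$. For any $m_i>1$ we have
\[
\sum_{t\in T(F)}\Xi(bt)\ll|b_n|^{-m_n}\prod_{i<n}|b_i/b_{i+1}|^{-m_i}.
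\]
So for large $B$, the function $|\det b|^B\sum_t\Xi(bt)$ decays to any prescribed order in $\max|b_i/b_j|$, uniformly in $|\det b|$. Its pseudo-Eisenstein series is therefore bounded, as in \cite[II.1.10]{MW}. Hence $\mathcal E_2\ll_B|\det g|^{-B}$, and likewise $\mathcal E_1\ll_B|\det g|^B$, for all large $B$. The product is integrable.
\end{proof}

\subsection{Transfers}
Fix $M=E^C$ with $|C|=\ell$ prime, and fix $r\geq1$. Put $n=60r/\ell$, and let $H\subset G$ be $\GL_r$ over $M$, viewed as an $F$-group. Let $o(v)\in\{1,2,3,5\}$ be the order of the decomposition group at $v$.

Let $\gamma\in H(F_v)$ be regular semisimple in $G$. Put $K=F_v[\gamma]\supset M_v$ and $A_x(t)=z\,\mathrm{adj}(t-X)\,y$. Writing $x=(g\gamma g^{-1},y,z)$, define
\begin{align*}
I(\gamma,\Phi)&=|D_G(\gamma)|^{1/2}\int_{G/T_K}\iint\Phi(x)\,\Omega(x)\,\xi_1(\N_{K/M_v}A_x(\gamma))^{-1}dy\,dz\,dg,\\
J(\gamma,h,\varphi)&=|D_H(\gamma)|^{1/2}\int_{H/T_K}\int_{M_v^r}h(g\gamma g^{-1})\varphi(y)\,\eta(\Delta^H_+(g\gamma g^{-1},y))\,dy\,dg .
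\end{align*}
Here $D_G,D_H$ are the Weyl discriminants, and $\Delta_+^H$ is $\Delta_+$ computed over $M_v$. We always take $\int\varphi\neq0$, with $\varphi=\one$ at the finite places. We say that $\Phi$ \textbf{transfers} to $h$ if $I=J$ for all $\gamma$. We ignore nonzero constants which depend only on the place and equal $1$ almost everywhere.

\begin{lem}\label{lem-transfer}
\begin{enumerate}
\item[(a)] Let $o(v)=1$, so that $H(F_v)$ is a Levi subgroup. Then $\Phi$ transfers to the constant term of $f=\iint\Phi\,dy\,dz$.
\item[(b)] Let $v$ have residue characteristic greater than $n$, and let $f$ be spherical. Then $f\otimes\one$ transfers to the spherical function $bf$ defined by $\tr\sigma(bf)=\tr(\Ind\sigma)(f)$.
\item[(c)] In the situation of {\rm(b)}, the function $|\det X|\mu_1(\det X)f(X)\one(Xy,z)$ transfers to $\xi_1(\det)\,bf$.
\item[(d)] Let $o(v)\notin\{1,\ell\}$, and let $\sigma_v$ be a supercuspidal representation of $H(F_v)$. Then some $f\otimes\one$ transfers to an $h$ with $\tr\sigma_v(h)\neq0$. Both $f$ and $h$ can be supported where the characteristic polynomial over $F_v$ is separable with all irreducible factors of degree $o(v)r$.
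\end{enumerate}
\end{lem}

\begin{proof}
We have $\N_{K/F_v}A_x(\gamma)=\pm\Delta_+(x)\Delta_-(x)$, with a sign depending only on $n$. In case (a) the weight in $I$ is therefore constant and $\eta_v=1$. The assertion is then parabolic descent.

Let $d=o(v)>1$. Then $\kappa_v$ is unramified of order $d$. If $d\neq\ell$, all places $w\mid v$ of $M$ have degree $d$. If $d=\ell$ the same is true, except for two places $w_1,w_2$ of degree one, where $\xi_{1,w_i}=\mu_{i,v}$. At a place of degree $d$ we have $\xi_{1,w}=\mu_2\circ\N$ and $\eta_w=1$. So the weight in $I$ is
\[
\kappa(\Delta_+(x))\,\kappa(\N_{K_{w_1}/F_v}A_x(\gamma))^{-1},
\]
where the second factor is omitted if $d\neq\ell$.

For (b), decompose $F_v^n=\bigoplus_wM_w^r$ and choose a parabolic subgroup with these blocks. If $d=\ell$, let its flag begin with the block $w_1$ and end with the block $w_2$. The weight at $g(\gamma,y,z)$ is a constant times
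\[
\kappa(\det g)\,\kappa(\N y_{w_2})\,\kappa(\N z_{w_1})^{-1}.
\]
This is invariant under the action of the unipotent radical on $(y,z)$. The Iwasawa decomposition therefore reduces $I$ to an integral of the constant term of $f$ over block diagonal points $x=(x_w)$.

Let $P_w$ be the characteristic polynomial of the block $w$. Then
\begin{align*}
\Delta_+(x)&=\pm\prod_w\Delta_+(x_w)\prod_{w<w'}\res(P_w,P_{w'}),\\
\N_{K_{w_1}/F_v}A_x(\gamma)&=\pm\Delta_+(x_{w_1})\Delta_-(x_{w_1})\prod_{w\neq w_1}\res(P_{w_1},P_w).
\end{align*}
A resultant involving a place of degree $d$ is a norm from that place, so $\kappa$ kills it. The resultant of $P_{w_1}$ and $P_{w_2}$ cancels. The weight is thus
\[
\kappa(\Delta_-(x_{w_1}))^{-1}\prod_{w\neq w_1}\kappa(\Delta_+(x_w)).
\]
At $w_2$ this is the weight in $J$, since $\eta_{w_2}=\kappa$. At $w_1$ it is the weight in $J$ after transposition, which fixes spherical functions.

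At a place of degree $d$ we need the following identity, for spherical $f$ on $G'=\GL_{rd}(F_v)$ and for $H'=\GL_r(M_w)$:
\[
|D_{G'}|^{1/2}\kappa(\Delta_+(\gamma,y))\int_{G'/T}f(g\gamma g^{-1})\kappa(\det g)\,dg=|D_{H'}|^{1/2}\int_{H'/T}bf(g\gamma g^{-1})\,dg .
\]
Here $T$ is the centralizer of $\gamma$. Up to a unit and a norm, $\Delta_+(\gamma,y)$ equals $\prod_{i<j}\res(Q_i,Q_j)$, where the $Q_i$ are the conjugates of the characteristic polynomial of $\gamma$ over $M_w$. So $\kappa(\Delta_+(\gamma,y))$ is the usual transfer factor. The identity is Waldspurger's fundamental lemma for automorphic induction \cite{Wa}; see also \cite{HH}. This proves (b), and the substitution $y\mapsto X^{-1}y$ gives (c).

In case (d) the weight in $I$ is a locally constant function of $X$ alone, and $\eta_v=1$. Choose a $G$-regular elliptic $\gamma_0\in H(F_v)$ close to $1$, and a small compact open neighborhood $\mathcal O$ of $P_{\gamma_0}$. Orbital integrals can be prescribed freely on the regular set, so we can arrange that $I=J=\one_{\mathcal O}(P_\gamma)$. Every $\gamma$ with $P_\gamma\in\mathcal O$ is elliptic and conjugate to an element close to $1$. On such elements the character of $\sigma_v$ is a nonzero constant \cite{Ho}. Weyl's integration formula gives $\tr\sigma_v(h)\neq0$.
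\end{proof}

\subsection{The polar term}
Fix distinct finite places $u,v_1,v',v''$ with
\[
o(u)=o(v_1)=1,\qquad\{o(v'),o(v''),\ell\}=\{2,3,5\},
\]
and with residue field at $u$ of cardinality greater than $n$. Let $\Phi=\bigotimes\Phi_v$ transfer to $h$, with each $\Phi_v$ as in Lemma \ref{lem-transfer}. We treat $F_\infty$ as one place and take $\Phi$ Schwartz on $G$ in the variable $X$. Assume that $\Phi_u$ is $2$-clean, that $\Phi_{v'}$ and $\Phi_{v''}$ are as in (d), and that $h_{v_1}$ acts by zero on all non-supercuspidal Bernstein components. Put
\[
R(\Phi)=\Lambda_n(\Phi)-\Lambda_n(\FF_V\Phi).
\]

\begin{prop}\label{prop-polar}
We have an absolutely convergent expansion
\begin{equation}\label{identity}
R(\Phi)=\sum_\sigma c(\sigma)\int_\RR\tr(\sigma\otimes|\det|^{it})(h)\,dt .
\end{equation}
Here $\sigma$ runs over the cuspidal representations of $\GL_r(\A_M)$ which are supercuspidal above $v_1$, modulo twists by $|\det|^{it}$. The constants $c(\sigma)$ are nonzero and independent of $\Phi$.
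\end{prop}

\begin{proof}
Only separable polynomials $P$ contribute. Suppose that $\rho_{K_1}$ is reducible for a field factor $K_1$ of $K=F[t]/P$. Then $C_1=\Gal(EK_1/K_1)$ is cyclic.

Suppose that $|C_1|=o(v')$. Then $E^{C_1}\subset K_1$ has a place of degree one above $v'$, whereas all places of $K_1$ above $v'$ have degree $o(v')r$. Hence $[K_1:F]\geq60r>n$, which is impossible. The case $|C_1|=o(v'')$ is excluded in the same way. If $C_1=1$, the local degrees above $v'$ give $[K_1:E]\geq r$, which is again impossible. So $C_1$ is conjugate to $C$, and the local degrees give $[K_1:M]\geq r$. Thus $K_1=K$, and there are exactly two $F$-embeddings $M\to K$. They pull the two characters in $\rho_K$ back to $\xi_1$ and $\xi_2$ in opposite orders.

By \eqref{voronoi} and the support condition at $u$, the number $R(\Phi)$ is the sum, over such $P$ and both embeddings, of the residue term at $\chi=(\xi_1\circ\N_{K/M})^{-1}|\cdot|$. These pairs correspond to $G$-regular elliptic conjugacy classes $\gamma$ in $H(F)$.

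Use the measures $d^\times t=\zeta_{K_v}(1)dt/|t|$, so that $\mathrm{vol}(\A_K^1/K^\times)$ is the residue of the complete zeta function of $K$. At $x=g(\gamma,y,z)$ we have $A_x(\gamma)=yzP'(\gamma)$. By the product formula, the term attached to $\gamma$ is, for large $S$ and up to a constant independent of $\gamma$,
\begin{equation}\label{term}
L^S(1,\eta\circ\N_{K/M})\prod_{v\in S}\zeta_{K_v}(1)\,I(\gamma,\Phi_v).
\end{equation}

Let $\mathcal E(g)$ be the constant Laurent coefficient at $s=1$ of the Eisenstein series
\[
\int_{\A_M^\times/M^\times}\sum_{y\in M^r\setminus0}\varphi(ag^{-1}y)\,\eta(\det ag^{-1})|\det ag^{-1}|^s\,d^\times a .
\]
Following \cite{JZ}, integrate $\mathcal E(g)\sum_{\gamma\in H(F)}h(g^{-1}\gamma g)$ over $\A_M^\times H(F)\backslash H(\A)$. Only $G$-regular elliptic $\gamma$ occur, so the integral converges absolutely. The period of $\mathcal E$ over $T_K$ is a Tate integral for the nontrivial character $\eta\circ\N_{K/M}$. Hence $\gamma$ contributes \eqref{term} with $J$ in place of $I$. So this integral is a fixed nonzero multiple of $R(\Phi)$.

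The kernel is cuspidal because of $h_{v_1}$. Its $\sigma$-component unfolds to Rankin--Selberg integrals at $s=1$. Where $\eta_v=1$, the local integral is $\int\varphi_v$ times the invariant inner product on the Whittaker model \cite{Be,Ba}. Where $\eta_v\neq1$, all the data are spherical. This gives \eqref{identity}, with $c(\sigma)$ a nonzero multiple of
\[
L^S(1,\sigma\times\sigma^\vee\otimes\eta)\big/\Res_{s=1}L^S(s,\sigma\times\sigma^\vee).
\]
The numerator is nonzero by \cite{Sh}. It is finite because $\sigma$ is supercuspidal at a place split in $E/M$, so that $\sigma\not\cong\sigma\otimes\eta$.
\end{proof}

\subsection{Automorphic induction under local conditions}
We now fix $\Phi_u$. Choose a point of $\X_n^2(F_u)$ whose matrix is diagonal, with unit entries which are distinct in the residue field. Let $a$ be the characteristic function of a small neighborhood of it, and let $\Phi_u=\psi(\lambda\tr X)a$ with $|\lambda|$ large.

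The constant term of $\iint\Phi_u\,dy\,dz$ on $T(F_u)$ is $\psi(\lambda\sum t_i)$ times a fixed nonzero function supported in $T(\mathcal O_u)$. Choose a character $(\chi_1,\dots,\chi_n)$ of $T(\mathcal O_u)$ which pairs nontrivially with it. Let $\mathfrak a$ be the smallest ideal on which $\psi(\lambda\,\cdot)$ is nontrivial. For some $t$ in the support, $\chi_i(1+e)=\psi(-\lambda t_ie)$ for all $e\in\mathfrak a$. So the $\chi_i$ are nontrivial and distinct.

Call a cuspidal representation $\sigma$ of $\GL_r(\A_M)$ \textbf{adapted} if it is supercuspidal above $v_1,v',v''$, and $(\Ind\sigma)_u$ is a sum of characters extending $\chi_1,\dots,\chi_n$. Then $\tr\sigma_u(h_u)\neq0$.

\begin{prop}\label{prop-AI}
Let $\sigma$ be adapted. Suppose that each finite place $v$ satisfies one of the following: $o(v)=1$; or $\sigma_v$ is unramified and the residue characteristic exceeds $n$; or $o(v)\notin\{1,\ell\}$ and $\sigma_v$ is supercuspidal. Then $\Ind\sigma$ is automorphic.
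\end{prop}

\begin{proof}
The representation $\sigma_E$ is cuspidal. Its stabilizer in $\Gamma$ is $C$, because the $\chi_i$ are distinct. By \eqref{mackey}, a cuspidal $\sigma'$ with $\Ind\sigma'=\Ind\sigma$ almost everywhere is $\sigma$ or $\sigma^\iota$. The same formula shows that $\Ind(\sigma\xi_1)$ is orthogonal to $\Ind(\sigma^\iota\xi_1)=\Ind(\sigma\xi_2)$. So these two systems differ at some place $v_2$ of large residue characteristic at which $\sigma$ is unramified.

Choose $\Phi$ as follows. At $u$ use the function above. At $v_2$ use Lemma \ref{lem-transfer}(c), with $\tr\sigma_{v_2}(h_{v_2})\neq0$ and $\tr\sigma^\iota_{v_2}(h_{v_2})=0$. At every other place use (a), (b) or (d), with $\tr\sigma_v(h_v)\neq0$; use (d) at $v'$ and $v''$. At $v_1$ take $f$ in the Bernstein component of $(\Ind\sigma)_{v_1}$, so that its constant term acts only on supercuspidal components. Let $S$ be a finite set of finite places, containing all those named, outside which $\sigma$ is unramified, the residue characteristic exceeds $n$, and $\Phi_v=\one$.

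Suppose that $\Ind\sigma$ is not automorphic. Let $\Pi$ be the irreducible admissible representation with this system of parameters. Its central character $\omega_0$ is unitary and automorphic. By \S\ref{ssec-sys}, $\Pi$ is not nearly equivalent to any automorphic representation.

We use the isolation theorem of Beuzart-Plessis, Liu, Zhang and Zhu \cite[Theorem 1.1, Remark 1.2(4) and \S3]{BLZZ}. For such $\Pi$ and any finite level, it gives a multiplier $m$ with two properties. First, $m$ acts by $1$ on $\Pi$. Second, $m\star f$ annihilates $L^2(G(F)\backslash G(\A),\omega_0)$ for every Schwartz function $f$ of that level. The multiplier is a finite sum of products of archimedean multipliers and spherical Hecke operators outside $S$.

Take the level to be $U$ at $u$, as in Proposition \ref{prop-null}. At the other places take it small enough for all the functions $\Phi_v(\cdot,y,z)$. Let $\tau$ be any spherical Hecke operator outside $S$, and put $\Psi=\tau\star m\star\Phi$, acting in the variable $X$.

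We next project to the central character. Choose a fundamental domain $\mathcal D$ for $\A^\times/F^\times$ which is relatively compact modulo $\RR_{>0}$. By weak approximation we may assume that its components on $S$ lie in a small subgroup fixing all the local data. Choose $b\in C_c^\infty(\RR_{>0})$ with $b(1)=1$, and put
\[
\Psi'(X,y,z)=b(|\det X|)\int_{\mathcal D}\omega_0(a)\Psi(aX,y,z)\,d^\times a .
\]
This is a Schwartz function with component $\Phi_u$, and it satisfies the hypothesis of Proposition \ref{prop-null}. So does $\Psi'_\epsilon(X,y,z)=\Psi'(X,y,\epsilon z)$, where $\epsilon>0$ acts at the infinite places. By \eqref{term} we have $R(\Psi'_\epsilon)=|\epsilon|^{-n}R(\Psi')$. Since $\Lambda_n(\Psi'_\epsilon)=0$,
\[
R(\Psi')=-|\epsilon|^n\Lambda_n(\FF_V\Psi'_\epsilon)=-\Lambda_n\big((\FF_V\Psi')(X,y/\epsilon,z)\big).
\]
The right side tends to zero with $\epsilon$, by dominated convergence. Thus $R(\Psi')=0$.

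Apply \eqref{identity} to the functions $\Psi(aX,y,z)$, and integrate over $a$ by Fourier inversion. We obtain
\[
\sum_{\sigma'}c(\sigma')\,\widehat\tau(\Ind\sigma')\,\widehat m(\Ind\sigma')\tr\sigma'(h)=0 .
\]
Here hats denote eigenvalues, and the sum runs over those $\sigma'$ for which $\Ind\sigma'$ has central character $\omega_0$. It converges absolutely, and $\tau$ is arbitrary. The Satake parameters of the $\Ind\sigma'$ are bounded at each place and stable under conjugate-inversion. By the Stone--Weierstrass theorem, the subsum with $\Ind\sigma'=\Ind\sigma$ outside $S$ vanishes. This subsum involves at most $\sigma$ and $\sigma^\iota$. The term of $\sigma^\iota$ is zero and the term of $\sigma$ is not, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

\subsection{Preparation}
We need three variants of known arguments. The first follows Ramakrishnan's descent criterion \cite[\S3.6]{Ra}.

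\begin{lem}\label{lem-patch}
Let $k\supset k_0$ be number fields, $\Sigma$ a system over $k$, and $S$ a finite set of places of $k_0$. For $v\in S$ let $L_v/k_{0,v}$ be a finite Galois extension. Consider the towers $L/k_0$ of cyclic extensions all of whose completions above each $v\in S$ are isomorphic to $L_v$. If $\Sigma_{kL}$ is automorphic outside $S$ for all these $L$, then so is $\Sigma$.
\end{lem}

\begin{proof}
Local Galois groups are solvable. We use induction on $\sum_v[L_v:k_{0,v}]$, treating alike all places above a given $v$. By the Grunwald--Wang theorem we are reduced to the following situation. There is an infinite family of cyclic extensions $L/k$ of prime degree $p$, each $\Sigma_L$ is automorphic outside $S$, and each place outside $S$ splits in infinitely many $L$.

Let $\widehat L$ be the character group of $\Gal(L/k)$. By cyclic induction, $A_L=\bigoplus_{\chi\in\widehat L}\Sigma\otimes\chi$ is automorphic. Fix $L_0$ in the family, and let $\mathcal B$ be the set of cuspidal constituents of $A_{L_0}$. Let $Y$ be the finite set of Hecke characters which twist some member of $\mathcal B$ into $\mathcal B$.

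For almost all $L$ we have $\widehat L\cap Y=1$. Then the equality
\[
\bigoplus_{\chi\in\widehat L}A_{L_0}\otimes\chi=\bigoplus_{\chi\in\widehat L_0}A_L\otimes\chi
\]
shows that $A_L=\bigoplus_{\chi\in\widehat L}\Pi(L)\otimes\chi$, with $\Pi(L)$ a sum of members of $\mathcal B$. So $\Pi(L)_L$ realizes $\Sigma_L$.

There are finitely many possibilities for $\Pi(L)$. If two occur infinitely often, realize them by fields $L,L'$ with $\widehat L\widehat L'\cap Y=1$. They have the same base change to $LL'$, and hence they coincide. So one $\Pi$ serves for almost all $L$. It agrees with $\Sigma$ at each place outside $S$, since that place splits in one of these $L$.
\end{proof}

In the next two lemmas, $\Sigma$ is a system over $k$ which is restricted or induced from an isobaric sum of cuspidal representations. Its exponents are less than $1/2$ in absolute value \cite{JS}.

\begin{lem}\label{lem-gamma}
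Let $\Sigma$ agree with an isobaric $\Pi$ outside $S$. Suppose that $L(s,\Sigma\otimes\chi)$ is meromorphic and has the expected functional equation, for a set of Hecke characters $\chi$ which is dense in the dual of $k_S^\times$. Then for all $v$ and all characters $\chi$ of $k_v^\times$,
\[
\gamma(s,\Pi_v\otimes\chi,\psi_v)=c_v\,\gamma(s,\Sigma_v\otimes\chi,\psi_v),\qquad L(s,\Pi_v\otimes\chi)=L(s,\Sigma_v\otimes\chi),
\]
where the $c_v$ are constants with $\prod c_v=1$. In particular $\Pi_v=\Sigma_v$ wherever $\Sigma_v$ is unramified.
\end{lem}

\begin{proof}
The product over $S$ of the ratios of $\gamma$-factors equals $1$ on a dense set of tuples $(\chi_v)$, hence on all tuples. So each ratio is constant. The bound on exponents prevents cancellation between the two $L$-factors in a $\gamma$-factor, so the $L$-factors agree.
\end{proof}

The set of all Hecke characters is dense in the dual of $k_S^\times$, because $k_S^\times$ injects into the id\`ele class group. So the lemma always applies to induced systems. Density persists if we prescribe $\chi$ on the units at finitely many places outside $S$.

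\begin{lem}\label{lem-converse}
Let $\Sigma$ have dimension $m\geq2$, and let $S$ be a finite set of finite places containing the ramified ones. At some places of $S$ fix a Bernstein component of $\GL_{m-1}(k_v)$, at least one of them supercuspidal. Suppose that for every cuspidal $\tau$ in these components, $L^S(s,\Sigma\times\tau)$, with its archimedean factors, is entire of finite order and has the expected functional equation. Then $\Sigma$ is automorphic outside $S$ and the infinite places.
\end{lem}

\begin{proof}
We follow Cogdell and Piatetski-Shapiro \cite{CPS}. To a vector $e$ in the product of the standard modules of the $\Sigma_v$ they attach Fourier series $\mathcal U_e$ and $\mathcal V_e$ of moderate growth. These are left invariant under the $k$-points of two opposite parabolic subgroups $Q,\overline Q$ of type $(m-1,1)$.

For $v\in S$ choose $e_v$ whose Whittaker function, restricted to $\GL_{m-1}$, has compact support modulo the unipotent group and is nonzero at $1$. Where a component has been fixed, take this restriction in the dual component. This is possible by the theory of the Kirillov model.

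The restrictions of $\mathcal U_e$ and $\mathcal V_e$ to $\GL_{m-1}(\A_k)$ are then cuspidal, and they pair only with the given $\tau$. The local integrals for $\mathcal U_e$ on $S$ are entire. So the hypothesis and Mellin inversion give $\mathcal U_e=\mathcal V_e$ on $\GL_{m-1}(\A_k)$, exactly as in \cite{CPS}.

Since $e^S$ is arbitrary, the two functions agree on $\GL_m(\A_k^S)U_S$, where $U_S$ is a principal congruence subgroup fixing $e_S$. Block triangular factorization shows that $Q(k)\cap U_S$ and $\overline Q(k)\cap U_S$ generate $\GL_m(k)\cap U_S$. By weak approximation the common function extends to an automorphic form. It is nonzero, because $Q(k)$ is dense in $Q(k_S)$ and the Whittaker function of $e$ is a Fourier coefficient of $\mathcal U_e$. Its Hecke eigenvalues outside $S$ are those of $\Sigma$. Now apply \S\ref{ssec-sys}.
\end{proof}

\subsection{Proof of Theorem \ref{artin}}
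After a twist, $\rho$ is the restriction of a totally odd representation $\rho_0$ over $F_0$. Apply Lemma \ref{lem-patch} with $k_0=F_0$ and $k=K$. Take $L_v=\RR$ at the infinite places, and let $L_v$ kill the ramification of $\rho_0$ at the ramified places.

Each resulting $L$ is totally real, and Proposition \ref{prop-odd} applies over $L$. So $(A_{KL})$ holds. If $\rho_{KL}$ is irreducible, it is automorphic at all places by \cite[Theorem 12.2]{JL}. Otherwise this follows from class field theory. Hence $\rho_K$ is automorphic. This gives $(A_K)$, since the local factors have no poles for $\mathrm{Re}(s)>0$. \qed

\subsection{Base change and induction}
We prove assertions (1) and (2) under the hypothesis of Theorem \ref{general}. By cyclic base change and induction we may assume that $C$ has prime order. In each use of Lemma \ref{lem-patch} we require places with Frobenius of orders $2$, $3$ and $5$ to split, so that the Galois group remains $A_5$.

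By that lemma it suffices to work over fields $F$ satisfying the assumptions of \S\ref{sec-trace}, provided that we obtain agreement at all unramified finite places. We may also assume that the representation to be lifted is \textbf{locally abelian}: each of its parameters is a sum of characters on the Weil group. For such a representation, Rankin--Selberg $\gamma$-factors are products of $\gamma$-factors of character twists.

\emph{Step 1: $\Ind\sigma$ is automorphic for every adapted $\sigma$.} Apply Lemma \ref{lem-patch}, with $u,v_1,v',v''$ split. Take $L_v=E_v$ at the other places where $\sigma$ ramifies or the residue characteristic is at most $n$. Over each resulting $L$, Proposition \ref{prop-AI} and Lemma \ref{lem-gamma} apply.

\emph{Step 2: base change.} Let $\pi$ be cuspidal and locally abelian on $\GL_m(\A_F)$, with $m\geq2$. Take $r=m-1$, and choose $u,v_1,v',v''$ where $\pi$ is unramified. Let $S$ consist of these places and the ramified places of $\pi$. For adapted $\sigma$, let $\Pi$ realize $\Ind\sigma$.

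By Lemma \ref{lem-gamma}, $L^S(s,\pi_M\times\sigma)$ equals $L^S(s,\pi\times\Pi)$, and it has the expected functional equation. Since $L(s,\Pi_u)=1$, no twist of $\pi^\vee$ by $|\det|^{it}$ occurs in $\Pi$. So this $L$-function is entire of finite order. Lemma \ref{lem-converse} shows that $\pi_M$ is automorphic, with agreement at the finite places outside $S$. A second, disjoint choice of auxiliary places gives agreement at all unramified places. This proves (1).

\emph{Step 3: Lemma \ref{lem-gamma} applies to $\pi_M$ for every cuspidal $\pi$.} Let $\chi$ be an adapted Hecke character of $M$, and let $\Pi$ realize $\Ind\chi$. We claim that $\Pi_v=(\Ind\chi)_v$ at every finite $v$.

Apply Lemma \ref{lem-gamma} over $F$, and over a cyclic extension with completion $E_v$. Over $E_v$ the parameter $(\Ind\chi)_v$ is a sum of characters, so the $L$-factors force $\Pi_v$ to have the same restriction. The degree $[E_v:F_v]$ is $1$ or a prime. Hence this restriction determines the constituents of dimension greater than one. The $L$-factors over $F_v$ determine the others, and the claim follows.

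At the complex places $\pi_v$ is a sum of characters, and the constants $c_v$ at these places have product $1$. So $L(s,\pi_M\otimes\chi)=L(s,\pi\times\Pi)$ has the expected functional equation. We can choose the auxiliary places outside any given finite set, so the adapted characters provide the required dense set.

\emph{Step 4: induction.} Let $\sigma$ be cuspidal and locally abelian over $M$, and let $\Ind\sigma$ have dimension $m$. Choose a finite place $v$ with $o(v)=1$ at which $\sigma$ is unramified. Let $S$ consist of $v$ and the ramified places of $\Ind\sigma$. Let $\pi$ be cuspidal on $\GL_{m-1}(\A_F)$ and supercuspidal at $v$, and let $\Pi$ realize $\pi_M$.

By Step 3, $L^S(s,\Ind\sigma\times\pi)$ equals $L^S(s,\sigma\times\Pi)$, and it has the expected functional equation. It is entire of finite order because $L(s,\Pi_w)=1$ for $w\mid v$. Lemmas \ref{lem-converse} and \ref{lem-gamma} now prove (2). \qed

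\section{Some group theory: descent}\label{sec-desc}

It remains to deduce (3) from (1) and (2). Let $\Pi$ be cuspidal and $\Gamma$-invariant over $E$, and write
\[
A:=\Ind_E^F\Pi=\sum m_i\pi_i
\]
with distinct cuspidal $\pi_i$. Since $A_E=60\,\Pi$, each $(\pi_i)_E$ is a multiple of $\Pi$. The multiple is $\langle(\pi_i)_E,\Pi\rangle=\langle\pi_i,A\rangle=m_i$. So $\Pi$ descends as soon as some $m_i=1$.

\begin{lem}\label{lem-five}
Either some $m_i=1$, or all $m_i$ are even.
\end{lem}

\begin{proof}
Let $|C|=5$. The five descents of $\Pi$ to $E^C$ form a torsor under $\langle\eta\rangle$, and $\iota$ inverts $\eta$. So exactly one descent $\sigma_0$ is fixed by $\iota$. Put $A_j=\Ind(\sigma_0\eta^j)$. Then $A=A_0+2A_1+2A_2$. There are two double cosets outside the normalizer of $C$, so \eqref{mackey} gives
\[
\langle A_0,A_0\rangle=4,\qquad\langle A_1,A_1\rangle=\langle A_2,A_2\rangle=3,\qquad\langle A_j,A_k\rangle=2\quad(0\leq j<k\leq2).
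\]
Hence $A_1=a+b+c$ and $A_2=a'+b+c$ for four distinct cuspidal representations $a,a',b,c$. If $A_0$ is twice a cuspidal representation, all $m_i$ are even. Otherwise $A_0$ has four distinct constituents. They cannot be $a,a',b,c$, since $\langle A_0,A_1\rangle=2$. So one of them occurs in neither $A_1$ nor $A_2$, and it has multiplicity one in $A$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{general}]
Let $|C|=2$, and let $\sigma^\pm$ be the two descents of $\Pi$ to $E^C$. The involution $\iota$ either fixes both or exchanges them. Since $\xi_1^\iota=\xi_1\eta$, replacing $\Pi$ by $\Pi\otimes\xi$ switches these alternatives. If $\Pi$ descends to $F$, the first one holds by (1).

Conversely, suppose that $\iota$ fixes $\sigma^\pm$. Put $B=\Ind\sigma^+-\Ind\sigma^-$. Then $B\equiv A\pmod2$, and $\langle B,B\rangle=4$ by \eqref{mackey}. If all $m_i$ were even, then $B=\pm2\pi_i$ for some $i$. This is impossible because $B$ has virtual dimension zero. By Lemma \ref{lem-five}, $\Pi$ descends. Thus exactly one of $\Pi$ and $\Pi\otimes\xi$ descends.

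For uniqueness, let $\pi$ and $\pi'$ be descents of $\Pi$, and let $C_\ell$ have order $\ell$. Their base changes to $E^{C_3}$ and $E^{C_5}$ agree, since in each case there is only one $\iota$-fixed descent. The identity of permutation characters
\[
2\cdot1=\Ind_{C_2}^\Gamma1+\Ind_{C_3}^\Gamma1+\Ind_{C_5}^\Gamma1-\Ind_1^\Gamma1
\]
then gives $2\langle\pi,\pi'\rangle\geq0+1+1-1>0$. So $\pi\cong\pi'$.
\end{proof}

Theorem \ref{main} follows from Theorems \ref{general} and \ref{artin}.

\begin{proof}[Proof of Corollary \ref{main-cor}]
Take $\rho$ to be a faithful representation of $\Gal(\widetilde E/F)$. Then $\xi$ is the quadratic character of $\widetilde E/E$. Base change follows from Theorem \ref{main}(1) and quadratic base change. An invariant cuspidal representation over $\widetilde E$ has exactly two descents to $E$, say $\Pi$ and $\Pi\otimes\xi$. Both are $\Gamma$-invariant, because $A_5$ has no subgroup of index two. Now apply Theorem \ref{main}(3).
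\end{proof}

\end{document}
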